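\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\Zz{{\mathbb Z}}
\def\Rr{{\mathbb R}}
\def\Cc{{\mathbb C}}
\def\Hh{{\mathbb H}}
\def\Ff{{\mathbb F}}
\def\Kk{{\mathbb K}}
\def\Ss{{\mathbb S}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\emb{\operatorname{emb}}
\def\imm{\operatorname{imm}}
\def\tr{\operatorname{tr}}
\def\TC{\operatorname{TC}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}

\begin{document}

\title[Embedding dimension of projective spaces]{On the embedding dimension and symmetrized topological complexity of projective spaces}
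\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded error, the least dimension of a Euclidean space in which a real, complex or quaternionic projective space embeds. The lower bounds of Atiyah and Hirzebruch in the complex and quaternionic cases are sharp up to an additive constant. The lower bound of Davis in the real case is sharp up to a bounded shift in the dimension of the projective space. Corresponding bounds follow for the fibrewise symmetrized topological complexity of real projective bundles.
\end{abstract}
\maketitle

\section*{Introduction}
An embedding of a closed manifold in $\Rr^k$ assigns to each pair of distinct points the direction of the chord joining them, and interchanging the points reverses the direction. In the metastable range any continuous rule with this symmetry guarantees that an embedding exists \cite{haefliger}.

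In the projective space of a Hermitian vector space $V$ over $\Kk=\Rr$, $\Cc$ or $\Hh$, two distinct lines can be opened out until they are orthogonal. So the embedding problem concerns the manifold $Q(V)$ of unordered pairs of orthogonal lines, and asks which multiples of the real line bundle $\lambda$ of orderings have a nowhere zero section. The same manifold governs symmetrized motion planning \cite{GL, gonzalez}. Crabb \cite{crabb} expressed that problem, for projective bundles, by the vanishing of a power of a stable cohomotopy Euler class on $Q$, and obtained lower bounds by passing to cohomology. Here we obtain upper bounds in stable cohomotopy itself.

Let $\alpha(n)$ be the number of $1$'s in the binary expansion of $n$, and put
$$
D(n)=\max\{4m-2\alpha(m)\mid m\geq 0,\ 2(m+\alpha(m)-1)\leq n\}.
$$
Writing $\emb$ for the smooth embedding dimension, we show in Theorem \ref{main} and Corollary \ref{dims} that there is a constant $C$ such that, for all $n\geq 1$,
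\begin{align*}
D(n)&<\emb(\Rr P^n)\leq D(n+C),\\
4n-2\alpha(n)&<\emb(\Cc P^n)\leq 4n-2\alpha(n)+C,\\
8n-2\alpha(n)-2&<\emb(\Hh P^n)\leq 8n-2\alpha(n)+C.
\end{align*}
The lower bounds are due to Davis \cite{davis} and to Atiyah and Hirzebruch \cite{AH}. The classical upper bounds, which come from Milgram's bilinear maps \cite{milgram, MR, steer}, improve on twice the dimension by $\alpha(n)+O(1)$. The lower bounds leave room for $2\alpha(n)$ in the complex and quaternionic cases, and typically for about $6\alpha(n)$ in the real case. As far as I know, later results, such as \cite{DZ, DDGM, DM}, narrow this gap only by a bounded amount. We do not compute $C$. The shift in the real case cannot be replaced by an additive constant (Example \ref{james}), and just below a large jump of $D$ the theorem does not in general fix $\emb(\Rr P^n)$ to within a constant.

The proof has three parts. Behind Davis's calculation lies a relation in the Brown--Peterson cohomology of $\Rr P^\infty\times\Rr P^\infty$ that makes $2$ divisible by a product of Euler classes. We first construct a ring spectrum in which such a relation holds and which detects stable cohomotopy classes up to a bounded loss. In this ring a power of the Euler class can be expanded by the binomial theorem (Section \ref{powers}), and the terms vanish for the arithmetic reasons given in Section \ref{binomial}. Finally, half of the expansion is transferred to $Q(V)$ (Section \ref{transfer}). The construction of the ring uses equivariant stable homotopy theory and is deferred to Section \ref{period}.

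\section{Preliminaries on the Euler class and the transfer}\label{prelim}
Except in Section \ref{spaces}, spectra are localized at $2$. A fibrewise spectrum $E$ over a space $Z$ is a functor from the $\infty$-groupoid $Z$ to spectra, and Postnikov truncations are formed fibrewise. For a virtual vector bundle $\xi$, a \emph{class of degree $\xi$} in the $E$-cohomology of $Z$ is a homotopy class of sections of $S^\xi\wedge E$. If $E$ is $m$-connective and $Z$ is a complex of dimension less than $m+\dim\xi$, every such class is zero. We call this vanishing \emph{for dimensional reasons}.

For the sphere spectrum $\Ss$ the classes of degree $\xi$ form the group $\omega^0(Z;\,-\xi)$ of \cite[Section 1]{crabb}. The zero section of a vector bundle $\xi$ is its Euler class $\gamma(\xi)$. A class vanishes on the sphere bundle $S(\xi)$ if and only if it is a multiple of $\gamma(\xi)$.

Our cohomology rings will be graded by integral combinations of a few complex vector bundles. No signs then arise, and classes that come from $\Ss$ are central. Write $\Ss_q=\tau_{<q}\Ss$. If a class in $\Ss_q$-cohomology vanishes in $\Ss_m$-cohomology and $lm\geq q$, then its $l$th power is zero.

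Let $d=\dim_\Rr\Kk$, and let $S(\Kk)$ be the group of scalars of norm $1$. The union of the spaces $Q(\Kk^{n+1})$ is the classifying space of $\Gamma=S(\Kk)\wr\Zz/2$. Besides $\lambda$ it carries the bundle $\beta$ with fibre $L\oplus M$ at $\{L,M\}$. It also carries the real $d$-dimensional bundle $\zeta$, called $\alpha$ in \cite{crabb}, with fibre $\Hom_\Kk(L,M)$, identified with $\Hom_\Kk(M,L)$ by the adjoint. In $\Ff_2$-cohomology, by \cite[Proposition 3.15]{crabb},
\begin{equation}\label{uw}
w_1(\lambda)\,w_d(\zeta)=0 .
\end{equation}

A unit vector $g:L\to M$ determines two orthogonal lines $L_\pm=(1\pm g)L$. The sphere bundle of $\zeta$ is
$$
f:BH\to B\Gamma,\qquad H=S(\Kk)\times\Zz/2 .
$$
Over $BH$ we have $L_-\cong L_+\otimes\lambda$, and the antipodal involution $\iota$ of $S(\zeta)$ interchanges $L_+$ and $L_-$. The tangent bundle $T$ along the fibres of $f$ is the tensor product of $\lambda$ with the adjoint bundle of $S(\Kk)$. Hence $w_{d-1}(T)=w_1(\lambda)^{d-1}$.

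Put $r=1$ if $\Kk=\Rr$ or $\Cc$, and $r=2$ if $\Kk=\Hh$. Let $\xi_1$, $\xi_2$ be the complex $r$-dimensional bundles $L_+$, $L_-$, complexified if $\Kk=\Rr$. Put $\Lambda=\Cc\otimes\lambda$, $\xi_3=r\Lambda$ and
$$
x=\gamma(\xi_1),\qquad y=\gamma(\xi_2)=\iota^*x,\qquad z=\gamma(\xi_3)=\gamma(\lambda)^{2r}.
$$
In $\Ff_2$-cohomology $z=x+y$.

Let $\tr$ be the Becker--Gottlieb transfer of $f$ \cite{BG}. It commutes with restriction to subspaces of $B\Gamma$ and satisfies
\begin{equation}\label{coset}
\tr(\eta\cdot f^*\theta)=\tr(\eta)\,\theta,\qquad f^*\tr(\eta)=\eta+\varepsilon\,\iota^*\eta ,
\end{equation}
where $\varepsilon\in\omega^0(BH)$ is the class of the map $-1:S^T\to S^T$. The second formula is the fibrewise Poincar\'e--Hopf theorem (see \cite{CJ}). It is applied to the vector field on the pullback of $S(\zeta)$ to $BH$ with a source on the diagonal section and a sink on the antipodal section.

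\begin{lem}\label{nilp}
In $\Ss_q$-cohomology, $(1-\varepsilon)z^{2q}=0$. If $\theta$ is a class on $B\Gamma$ with $f^*\theta=0$, then $(z^2\theta)^q=0$.
\end{lem}
\begin{proof}
On $S(T)$ we have $w_1(\lambda)^3=0$. Its integral Bockstein is $c_1(\Lambda)^2$. So on $S(T)$ the class $z^2$ vanishes in $\Ss_1$-cohomology and $z^{2q}$ vanishes in $\Ss_q$-cohomology. Thus $z^{2q}$ is a multiple of $\gamma(T)$, and $\varepsilon\gamma(T)=\gamma(T)$.

In $\Ff_2$-cohomology $\theta$ is a multiple of $w_d(\zeta)$, so $z\theta$ is zero by \eqref{uw}. Hence $z\theta$ is divisible by $2$ in $\Ss_1$-cohomology. There $2z=0$, and so $z^2\theta=0$.
\end{proof}

We shall run the argument in two versions, distinguished by a parameter $\delta$. Over $B\Gamma$ put
$$
U=\begin{cases}\Lambda&\text{if $\delta=0$ (any $\Kk$),}\\
(\Cc\otimes\beta)\oplus\Lambda&\text{if $\delta=1$ ($\Kk=\Rr$ only),}\end{cases}
\qquad a=\gamma(U),\qquad v=\dim_\Rr U=2+4\delta .
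$$
Thus $(\delta,r)$ is $(0,1)$, $(0,2)$ or $(1,1)$, and over $BH$
\begin{equation}\label{asq}
a^2=(xy)^{2\delta}z^{2/r}.
\end{equation}

\section{Projective spaces and bundles}\label{spaces}
\begin{thm}\label{main}
There is a constant $C$ with the following property. Consider these conditions on $\Kk$ and positive integers $n$, $k$.
\par\noindent{\rm (0)} $\Kk=\Rr$ and $k\geq D(n+C)$.
\par\noindent{\rm (1)} $k\geq 2dn-2\alpha(n)+C$.
\par\noindent{\rm (2)} The stable cohomotopy Euler class of $\lambda$ on $Q(\Kk^{n+1})$ satisfies $\gamma(\lambda)^k=0$.
\par\noindent{\rm (3)} The vector bundle $k\lambda$ over $Q(\Kk^{n+1})$ has a nowhere zero section.
\par\noindent{\rm (4)} The projective space $\Kk P^n$ embeds smoothly in $\Rr^k$.

Then each of {\rm (0)} and {\rm (1)} implies {\rm (2)}, {\rm (3)} and {\rm (4)}.
\end{thm}
\begin{proof}
We show in Section \ref{transfer} that, for a suitable $C$, each of (0) and (1) implies (2) after localization at $2$. The class $\gamma(\lambda)$ vanishes on the double cover, and therefore vanishes when $2$ is inverted. This gives (2).

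Both conditions force $k\geq 2dn-O(\log n)$. So for large $n$ we have $\dim Q(\Kk^{n+1})<2(k-1)$, and in this range (2) implies (3) \cite[Section 1]{crabb}. The complement of the diagonal in $\Kk P^n\times\Kk P^n$ retracts equivariantly onto the space of orthogonal pairs \cite[Lemma 3.1]{crabb}. Hence (3) gives an equivariant map from this complement to $S^{k-1}$. For large $n$ also $2k\geq 3(dn+1)$, and Haefliger's theorem \cite{haefliger} gives (4).

For the finitely many remaining $n$, enlarge $C$ so that $k\geq 2dn$. Then (3) holds by general position and (4) by Whitney's theorem.
\end{proof}

Davis \cite{davis} proved that $\Rr P^{2(m+\alpha(m)-1)}$ does not immerse in $\Rr^{4m-2\alpha(m)}$. Atiyah and Hirzebruch \cite{AH} proved that $\Cc P^n$ does not embed in $\Rr^{4n-2\alpha(n)}$ and that $\Hh P^n$ does not embed in $\Rr^{8n-2\alpha(n)-2}$. Writing $\imm$ for the immersion dimension, we obtain the following.

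\begin{cor}\label{dims}
For all $n\geq 1$,
$$
D(n)<\imm(\Rr P^n)\leq\emb(\Rr P^n)\leq D(n+C).
$$
Moreover, $\emb(\Cc P^n)=4n-2\alpha(n)+O(1)$ and $\emb(\Hh P^n)=8n-2\alpha(n)+O(1)$.
\end{cor}

\begin{rem}
Since $D$ is non-decreasing and $D(n)\leq 2n$, the sum of $D(n+C)-D(n)$ over $n\leq N$ is at most $2C(N+C)$. So $\emb(\Rr P^n)-D(n)$ is bounded on average, and so is the difference between the embedding and immersion dimensions of $\Rr P^n$.
\end{rem}

\begin{ex}\label{james}
Let $n=2^e-1$ with $e\geq 4$. James \cite{james} showed that $\Rr P^n$ does not immerse in $\Rr^{2n-2e-2}$. With condition (1) this gives
$$
\emb(\Rr P^{n})=2n-2e+O(1).
$$
On the other hand $D(n)=2n-6e+O(\log e)$. Thus $\emb(\Rr P^n)-D(n)$ is unbounded.
\end{ex}

For a bundle $E\to B$, let $\TC_B(E)$ and $\TC^\Sigma_B(E)$ be the fibrewise topological complexity and its symmetrized version, normalized as in \cite{crabb}.

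\begin{cor}
Let $\xi$ be a real vector bundle of dimension $n+1\geq 2$ over a non-empty finite complex $B$. Then its projective bundle $P(\xi)$ satisfies
$$
D(n)<\TC_B(P(\xi))\leq\TC^\Sigma_B(P(\xi))\leq D(n+\dim B+C).
$$
\end{cor}
\begin{proof}
Restriction to a fibre gives $\TC_B(P(\xi))\geq\TC(\Rr P^n)$. By \cite{FTY}, $\TC(\Rr P^n)$ equals $\imm(\Rr P^n)$, except that it equals $n$ for $n=1,3,7$. In every case it exceeds $D(n)$.

Embed $\xi$ in the trivial bundle with fibre $V=\Rr^{n+1+\dim B}$. This maps the bundle $Q(\xi)$ of unordered orthogonal pairs to $Q(V)$, compatibly with $\zeta$. The map $\{L,M\}\mapsto\{L_+,L_-\}$ of $Q(V)$ to itself pulls $\lambda$ back to $\zeta$. By Theorem \ref{main}, $k\zeta$ has a nowhere zero section over $Q(\xi)$ for $k=D(n+\dim B+C)$. Now apply the implication (1)$\implies$(3) of \cite[Theorem 3.11]{crabb}.
\end{proof}

\section{Binomial coefficients}\label{binomial}
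The exponent of $2$ in $\binom{m+m'}{m}$ is
$$
\nu(m,m')=\alpha(m)+\alpha(m')-\alpha(m+m'),
$$
the number of carries in the binary addition of $m$ and $m'$. Let $A$, $A'$ and $c\geq 0$ be integers. A triple $(s,m,m')$ of non-negative integers is \emph{admissible} for $(A,A',c)$ if
$$
m+\delta s\leq A,\qquad m'+\delta s\leq A',\qquad m+m'=c+s .
$$
We say that $(A,A',c)$ has \emph{margin} $h$ if $\nu(m,m')\geq rs+h$ for every admissible triple.

\begin{lem}\label{margin}
Suppose that $A,A'\geq 0$, that $c\leq A+A'$, and that $(A,A',c)$ has margin $h\geq 1$. Then $c>\max(A,A')$. Define $t$ and $s_0$ by
$$
2^t\leq c<2^{t+1},\qquad s_0=\lfloor (A+A'-c)/(1+2\delta)\rfloor .
$$
\par\noindent{\rm (a)} We have $t\geq rs_0+h$.
\par\noindent{\rm (b)} If $A=A'$ and $h\geq 2$, then $c-2^t\geq 2^{rs_0+h-2}$.
\par\noindent{\rm (c)} If $i+i'=2^t$ with $i,i'\geq 0$, and $p\geq 0$, then
$$
(A-i-2\delta p,\ A'-i'-2\delta p,\ c-2^t+2p/r)
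$$
has margin $h-\nu(i,i')+2p$.
\end{lem}
\begin{proof}
No admissible triple has $\nu(m,m')=0$. In particular none has $m=0$ or $m'=0$, and taking $s=0$ shows that $c>\max(A,A')$.

A value $s$ occurs in an admissible triple exactly when $s\leq s_0$ and $\delta s\leq\min(A,A')$. If $\min(A,A')<\delta s_0$, then $s=\min(A,A')$ would occur with $m=0$ or $m'=0$. So $s_0$ occurs. Every admissible triple has $c+s<2^{t+1}$. For otherwise, decreasing $s$, $m$ and $m'$, we would find one with $m+m'=2^{t+1}-1$, and so with no carries. Hence $\nu(m,m')\leq t$, which proves (a).

(b). The triple with $s=s_0$ and $m-m'\in\{0,1\}$ is admissible, and it has $\nu(m,m')\leq\alpha(c+s_0)$. So $\alpha(c-2^t+s_0)\geq rs_0+h-1$, and $c-2^t+s_0+1\geq 2^{rs_0+h-1}$. Finally, $s_0+1\leq 2^{rs_0+h-2}$.

(c). Let $(s,m,m')$ be admissible for the new data. Then $(s+2p/r,m+i,m'+i')$ is admissible for $(A,A',c)$, and so $m+m'<2^t$. Therefore $\alpha(m+m'+2^t)=\alpha(m+m')+1$. By the subadditivity of $\alpha$,
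$$
\nu(m,m')+\nu(i,i')\geq\nu(m+i,m'+i')\geq rs+2p+h .\qedhere
$$
\end{proof}

\begin{lem}\label{supply}
{\rm (a)} If $\delta=0$ and $0\leq\Delta\leq 2A$, then $(A,A,2A-\Delta)$ has margin $\alpha(A)-r\Delta-1$.
\par\noindent{\rm (b)} If $\delta=1$ and $A,h\geq 0$, then $(A,A,\frac12D(2A+2h)+h+4)$ has margin $h$.
\end{lem}
\begin{proof}
If $m'\leq m$, there is an integer $l$ with
\begin{equation}\label{ell}
m'\leq l\leq m,\qquad \alpha(l)\leq\nu(m,m')+1 .
\end{equation}
If $m=m'$, take $l=m$. Otherwise keep the digits of $m$ down to and including the first one at which $m$ and $m'$ differ, and replace the rest by zeros. Each common digit $1$ of $m$ and $m'$ produces a carry, so \eqref{ell} holds.

(a). For an admissible triple with $m'\leq m$ we have $0\leq A-l\leq\Delta-s$. So
$$
\nu(m,m')+1\geq\alpha(A)-\alpha(A-l)\geq\alpha(A)-r(\Delta-s).
$$

(b). Put $b=A+h$, and let $\mu$ be the largest integer with $\mu+\alpha(\mu)\leq b+1$. Since $2m-\alpha(m)$ increases with $m$, we have $D(2b)=4\mu-2\alpha(\mu)$. The maximality of $\mu$ gives $b\leq\mu+\alpha(\mu)$.

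Suppose that $(s,m,m')$ is admissible for $(b,b,c)$, with $m'\leq m$ and $\nu(m,m')\leq s$. Then $l+\alpha(l)\leq m+s+1\leq b+1$, so $l\leq\mu$. As $2\alpha(j)\leq j+1$ for all $j\geq 0$, we have $l-2\alpha(l)\leq\mu-2\alpha(\mu)+1$. Hence
$$
c=m+m'-s\leq b+l-2s\leq b+2+l-2\alpha(l)\leq 2\mu-\alpha(\mu)+3 .
$$
So for $c=\frac12D(2b)+4$ every triple admissible for $(b,b,c)$ has $\nu(m,m')>s$. Finally, if $(s,m,m')$ is admissible for $(A,A,c+h)$, then $(s+h,m,m')$ is admissible for $(b,b,c)$.
\end{proof}

\section{Powers of the Euler class}\label{powers}
The following proposition is proved in Section \ref{period}.

\begin{prop}\label{ring}
There are a connective associative fibrewise ring spectrum $R$ over $B\Gamma$ and a class $W$ of degree $-2U$ in $R$-cohomology such that
$$
a^2W=4 .
$$
Moreover, for some $C_0\geq 1$ there is a map $\rho:R\to S^{C_0U}$ over $BH$ such that $\rho(1)=a^{C_0}$ and $\iota^*\rho\simeq\rho$.
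\end{prop}

Put $R[j,j')=\tau_{\geq 2vj}\tau_{<2vj'}R$, and let $\cR_N$ be the $R[0,N)$-cohomology ring of $BH$. Multiplication in $R$ gives pairings
$$
R[j,j+l)\wedge R[j',j'+l)\to R[j+j',j+j'+l).
$$
The sphere $S^{2U}$ is $2v$-connective, so $W$ lifts uniquely to $\tau_{\geq 2v}R$. Hence $4=0$ in $\cR_1$, and $4$ annihilates all cohomology with coefficients in a layer $R[j,j+1)$. For $e\geq 0$ write
$$
[e]=2^\kappa a^{2p},\qquad\text{where $e=\kappa+2p$, $\kappa\in\{0,1\}$.}
$$
In $R$-cohomology $2[e]$ is a multiple of $[e+1]$.

The next lemma is a substitute for the binomial theorem. Its proof is modelled on the ghost components of Witt vectors.

\begin{lem}\label{witt}
There is a constant $t_0$ such that, for $N\geq 1$ and $t\geq 2N+t_0$, the following statements hold in $\cR_N$.
\par\noindent{\rm (a)} The class $z^{2^t}$ lies in the ideal generated by the elements $[\nu(i,i')]\,x^iy^{i'}$ with $i+i'=2^t$.
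\par\noindent{\rm (b)} We have $z^{2^t}=\Xi_t+\iota^*\Xi_t$ for a class $\Xi_t$ in the ideal generated by these elements together with $(xy)^{2^{t-1}}$.
\end{lem}
\begin{proof}
Call a class in $\cR_N$ \emph{central} if it commutes with every class having coefficients in a suspension of some $R[j,j+l)$ with $l\leq N$.

\emph{Step 1: orientations.} The spherical fibration of $\xi_3-\xi_1$ has finite order on a finite skeleton of $BH$. So, for some power $c_0$ of $2$, there is a class of degree $4c_0(\xi_3-\xi_1)$ in $\Ss_{4v}$-cohomology that restricts to $1$ at a point. Its image $u_1\in\cR_1$ is central and lifts to $\cR_2$.

Suppose that $u_N\in\cR_N$ is central and has a lift $u\in\cR_{N+1}$. We claim that $u_{N+1}=u^4$ is central and lifts to $\cR_{N+2}$. If $\eta$ has coefficients in $R[j,j+N+1)$, the commutator $[u,\eta]$ comes from the layer $R[j+N,j+N+1)$. It therefore commutes with $u$ and is annihilated by $4$. Hence $[u^4,\eta]=4u^3[u,\eta]=0$. The obstruction to lifting from $\cR_{N+1}$ to $\cR_{N+2}$ is the boundary map $\partial$ of a square-zero extension. It is a derivation with values in a layer, and so $\partial(u^4)=4u^3\partial u=0$.

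We obtain central classes
$$
X_N=x^{c_04^N}u_N,\qquad Y_N=\iota^*X_N\ \in\cR_N
$$
of degree $c_04^N\xi_3$, such that $X_{N+1}$ and $Y_{N+1}$ reduce to $X_N^4$ and $Y_N^4$.

\emph{Step 2: a ring homomorphism.} For $0\leq p<N$ and a central class $\eta\in\cR_{N-p}$, the product $W^p\eta$ is defined with coefficients in $R[p,N)$. Let $V^p\eta\in\cR_N$ be the image of $a^{2p}W^p\eta$, and put $V^N=0$. These operations commute with reduction in $N$. Suppressing reductions from the notation, we have
\begin{equation}\label{V}
V^{p+1}\eta=4V^p\eta,\qquad
V^p\eta\cdot V^{p'}\eta'=V^{p'}\eta'\cdot V^p\eta=4^pV^{p'}(\eta\eta')\quad(p\leq p').
\end{equation}
The first identity holds because $a^2W=4$. For the second, $\cR_N$ acts on $R[p',N)$ through $\cR_{N-p'}$, where $V^p\eta$ becomes $4^p\eta$.

Let $\cW_N\subseteq\Zz[X,Y]$ be the subring spanned by the elements $4^p(X^iY^j)^{4^{N-p}}$ with $0\leq p\leq N$. Define $\varphi_N:\cW_N\to\cR_N$ by
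$$
\varphi_N\bigl(4^p(X^iY^j)^{4^{N-p}}\bigr)=V^p(X_{N-p}^iY_{N-p}^j).
$$
By \eqref{V} this is well defined and multiplicative. We have $\cW_{N+1}\subseteq\cW_N$, and on $\cW_{N+1}$ the map $\varphi_{N+1}$ reduces to $\varphi_N$. Also $\varphi_N$ converts the interchange of $X$ and $Y$ into $\iota^*$, because $a$ and $W$ come from $B\Gamma$.

Let $b\geq 2N+1$ and $i+i'=2^b$. Put $e=\nu(i,i')$ and $p=\lfloor e/2\rfloor$. Then $i$ and $i'$ are divisible by $2^{b-e}$, and hence by $4^{N-p}$ if $p\leq N$. So the term $\binom{2^b}{i}X^iY^{i'}$ lies in $\cW_N$. Its image under $\varphi_N$ is zero if $p\geq N$, and is in any case a multiple of $[e]\,x^{c_0i}y^{c_0i'}$. The monomial $(XY)^{2^{b-1}}$ also lies in $\cW_N$, and its image is a multiple of $(xy)^{c_02^{b-1}}$.

\emph{Step 3: the expansion.} We show that there is a constant $b_0\geq 3$ such that
\begin{equation}\label{expand}
\varphi_N\bigl((X+Y)^{2^b}\bigr)=z^{c_02^b}\qquad\text{for $b\geq 2N+b_0$.}
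\end{equation}
For $N=1$ the left side is $(X_1+Y_1)^{2^{b-2}}$, since $(X+Y)^8\equiv(X^4+Y^4)^2$ modulo $4$. The difference $X_1+Y_1-z^{4c_0}$ comes from $\Ss_{4v}$-cohomology and vanishes in $\Ff_2$-cohomology. Its image in the cohomology with coefficients $\pi_0R$ is therefore divisible by $2$, and has square zero. So the difference is nilpotent in $\cR_1$. As $4=0$ in this ring, \eqref{expand} holds for $N=1$ if $b_0$ is large.

Assume \eqref{expand} for $N$, and let $b\geq 2N+b_0$. Then $(X+Y)^{2^b}\in\cW_{N+1}$, and its image is $z^{c_02^b}+\eta$ with $\eta$ in the kernel of $\cR_{N+1}\to\cR_N$. Since $\eta^2=0$ and $4\eta=0$, taking fourth powers gives \eqref{expand} for $N+1$.

Part (a) now follows from Step 2, with $2^t=c_02^b$, because $\nu(c_0i,c_0i')=\nu(i,i')$. For (b), apply $\varphi_N$ to the sum of the terms of $(X+Y)^{2^b}$ with $i<i'$ and half of the middle term.
\end{proof}

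For integers $A$, $A'$ let
$$
P(A,A')=S((A+1)\xi_1)\times_{BH}S((A'+1)\xi_2),
$$
which is empty if $A<0$ or $A'<0$. Otherwise it is homotopy equivalent to the quotient of a product of two spheres by a free action of $H$. For $\Kk=\Rr$ this quotient is $\Rr P^{2A+1}\times\Rr P^{2A'+1}$, and for $\Kk=\Cc$ or $\Hh$ it has dimension $2r(A+A'+1)-1$. We shall use two facts.

First, $z^c$ vanishes on $P(A,A')$ if $c>A+A'$. For $\Kk=\Cc$ or $\Hh$ this holds for dimensional reasons. For $\Kk=\Rr$ it holds because $\xi_3=\xi_1\otimes\xi_2$ is pulled back from $\Cc P^A\times\Cc P^{A'}$.

Secondly, for $i,i'\geq 0$,
\begin{equation}\label{gysin}
\text{if $\eta$ vanishes on $P(A-i,A'-i')$, then $x^iy^{i'}\eta$ vanishes on $P(A,A')$.}
\end{equation}
Indeed, for $i\leq A$ the space $S((A+1)\xi_1)$ is the union of two open sets that deform into $S((A+1-i)\xi_1)$ and $S(i\xi_1)$, and $x^i$ vanishes on the second. If $i>A$, then $x^i$ vanishes on the whole space. The same applies to $\xi_2$.

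\begin{prop}\label{window}
Put $h_0=t_0+5$. If $\kappa\in\{0,1\}$ and $(A,A',c)$ has margin $h_0-\kappa$, then $2^\kappa z^c$ vanishes in the $R$-cohomology of $P(A,A')$.
\end{prop}
\begin{proof}
We use induction on $A+A'$, and may assume that $A,A'\geq 0$ and $c\leq A+A'$. Take $t$ and $s_0$ from Lemma \ref{margin}, and put $N=\lfloor r(s_0+1)/2\rfloor+1$. Then
$$
\dim P(A,A')-2rc\leq 2r(A+A'-c+1)\leq vr(s_0+1)<2vN .
$$
So, for dimensional reasons, it is enough to prove the vanishing with coefficients $R[0,N)$.

By Lemma \ref{margin}(a), $t\geq rs_0+t_0+4\geq 2N+t_0$. Lemma \ref{witt}(a) therefore reduces us to showing that $2^\kappa[e]\,x^iy^{i'}z^{c-2^t}$ vanishes on $P(A,A')$, where $i+i'=2^t$ and $e=\nu(i,i')$. Write $\kappa+e=\kappa'+2p$ with $\kappa'\in\{0,1\}$. By \eqref{asq} this class is a multiple of
$$
x^{i+2\delta p}\,y^{i'+2\delta p}\cdot 2^{\kappa'}z^{c-2^t+2p/r}.
$$
The data in Lemma \ref{margin}(c) have margin $h_0-\kappa-e+2p=h_0-\kappa'$. The inductive hypothesis and \eqref{gysin} complete the proof.
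\end{proof}

\section{Symmetrization}\label{transfer}
Let $V_A$ be $\Rr^{2A+2}$ if $\Kk=\Rr$, and $\Kk^{A+1}$ otherwise. Then $\dim Q(V_A)\leq 4rA+1$. Over $Q(V_A)$ the lines $L_\pm$ lie in $V_A$. So the map $S(\zeta\,|\,Q(V_A))\to BH$ lifts to $P(A,A)$.

In the $\Ss_q$-cohomology of $B\Gamma$, let $\cT$ be the image of $\tr$. By \eqref{coset} it is an ideal, and it is annihilated by the kernel of $f^*$. Given $N$ with $2N>C_0$, put
$$
q=v(2N-C_0).
$$
Then $\rho$ induces a map $R[0,N)\to S^{C_0U}\wedge\Ss_q$. For $t\geq 2N+t_0$ we can therefore define
$$
\theta_t=\bigl(a^{C_0}z^{2^t}-\tr(\rho\,\Xi_t)\bigr)\,z^{2q}
$$
in the $\Ss_q$-cohomology of $B\Gamma$. By \eqref{coset}, Lemma \ref{nilp} and the symmetry of $\rho$,
$$
z^{2q}f^*\tr(\rho\,\Xi_t)=z^{2q}\rho(\Xi_t+\iota^*\Xi_t)=a^{C_0}z^{2^t+2q}.
$$
Hence
\begin{equation}\label{theta}
f^*\theta_t=0,\qquad \theta_t\cT=0,\qquad \theta_t\equiv a^{C_0}z^{2^t+2q}\pmod{\cT}.
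\end{equation}

\begin{lem}\label{ideal}
If $t_0$ is chosen large enough, then for all $N$ and $q$ as above, and $t=2N+t_0$, we have $2q\leq 2^t$ and
$$
a^{12C_0}z^{36\cdot 2^t}\in\cT\quad\text{in $\Ss_q$-cohomology.}
$$
\end{lem}
\begin{proof}
First take $\delta=0$, so that $a$ divides $z$ and $2^t=2^{q/2+C_0+t_0}$. By Lemma \ref{nilp}, $(z^2\theta_t)^q=0$. So $z^c\in\cT$ for $c=q(C_0+2^t+2q+2)$, which is $O(2^q)$. The available values of $q$ form an arithmetic progression. Hence there is a constant $C'$ such that, for every $m\geq 1$,
$$
z^c\in\cT\text{ in $\Ss_m$-cohomology whenever }c\geq 2^{m+C'}.
$$
This statement does not involve $\delta$.

Now take either value of $\delta$, and enlarge $t_0$ so that $t_0\geq\max(C',3)$. As $q\leq 12N$, we have $2q\leq 2^t$. In $\Ss_m$-cohomology, with $m=\min(N,q)$, the class $z^{2^t}$ lies in $\cT$, and so $\theta_tz^{2^t}=0$. Therefore $(\theta_tz^{2^t})^{12}=0$ in $\Ss_q$-cohomology. By \eqref{theta} this class is congruent modulo $\cT$ to $a^{12C_0}z^{12(2^{t+1}+2q)}$.
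\end{proof}

Fix such a $t_0$, with $h_0=t_0+5$ as before, and put $h_1=2C_0+t_0+11$.

\begin{prop}\label{sym}
If $A\geq 0$ and $(A,A,c)$ has margin $h_1$, then $a^{13C_0}z^c$ vanishes in the stable cohomotopy of $Q(V_A)$.
\end{prop}
\begin{proof}
If $c>2A$, this holds for dimensional reasons. Otherwise take $t$ and $s_0$ from Lemma \ref{margin}, and put
$$
c'=c-2^t,\qquad N=\lceil r(s_0+1)/2\rceil+C_0,\qquad q=v(2N-C_0).
$$
Then $\dim Q(V_A)-2rc\leq 2r(2A-c)+1\leq vr(s_0+1)<q$. So it is enough to prove the vanishing in $\Ss_q$-cohomology.

As $2N\leq rs_0+2C_0+3$, Lemma \ref{margin}(b) gives
$$
2^t>c'\geq 2^{rs_0+h_1-2}\geq 64\cdot 2^{2N+t_0}.
$$
Thus $\Xi_t$ and $\theta_t$ are defined, and $a^{12C_0}z^{c'-2q}\in\cT$ by Lemma \ref{ideal}. The product of this class with $\theta_t$ is zero by \eqref{theta}. In other words,
$$
a^{13C_0}z^c=a^{12C_0}\tr\bigl(\rho(\Xi_t\,z^{c'})\bigr).
$$

It remains to see that $\Xi_tz^{c'}$ vanishes on $P(A,A)$. By Lemma \ref{witt}(b) it is a sum of multiples of classes $[e]\,x^iy^{i'}z^{c'}$ with $i+i'=2^t$ and $e\geq\nu(i,i')-1$. Write $e=\kappa+2p$ with $\kappa\in\{0,1\}$. The data in Lemma \ref{margin}(c) have margin
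$$
h_1-\nu(i,i')+2p\geq h_1-1-\kappa\geq h_0-\kappa .
$$
So each of these classes vanishes on $P(A,A)$, by Proposition \ref{window}, \eqref{asq} and \eqref{gysin}.
\end{proof}

When $\delta=1$ we must also remove a power of $\gamma(\beta)$.

\begin{lem}\label{cancel}
Let $\Kk=\Rr$, and let $\eta$ be a stable cohomotopy class on $B\Gamma$ of degree $\xi$, where $\dim\xi\geq m$. If $\gamma(\beta)\eta$ vanishes on $Q(\Rr^{m+1})$, then $\eta$ vanishes on $Q(\Rr^m)$.
\end{lem}
\begin{proof}
Projecting the last basis vector of $\Rr^{m+1}$ onto $L\oplus M$ gives a section of $\beta$ with zero set $Q(\Rr^m)$. It has length $1$ on a submanifold $Z$ of dimension $m$. The complement of $Z$ is the open disc bundle of $\beta$ over $Q(\Rr^m)$. The Thom isomorphism identifies classes of degree $\xi$ on $Q(\Rr^m)$ with classes of degree $\xi+\beta$ on the pair $(Q(\Rr^{m+1}),Z)$. The image of $\eta$ in the cohomotopy of $Q(\Rr^{m+1})$ is $\gamma(\beta)\eta$. The kernel of this map comes from classes of degree $\xi+\beta-\Rr$ on $Z$, and these vanish for dimensional reasons.
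\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
(1)$\implies$(2). Take $\delta=0$. Let $A=\lfloor n/2\rfloor$ if $\Kk=\Rr$, and $A=n$ otherwise. Then $\Kk^{n+1}\subseteq V_A$, $4rA\leq 2dn$ and $\alpha(A)\geq\alpha(n)-1$. If $\alpha(A)\leq h_1$, then (2) holds for dimensional reasons when $C$ is large. Otherwise put $\Delta=\lfloor(\alpha(A)-h_1-1)/r\rfloor$. By Lemma \ref{supply}(a) and Proposition \ref{sym}, $\gamma(\lambda)^k$ vanishes on $Q(V_A)$ for
$$
k=26C_0+2r(2A-\Delta)\leq 2dn-2\alpha(n)+O(1).
$$

(0)$\implies$(2). Take $\delta=1$, so that $a=\gamma(\beta)^2\gamma(\lambda)^2$. Put
$$
A=\lfloor n/2\rfloor+13C_0,\qquad c=\tfrac12D(2A+2h_1)+h_1+4 .
$$
By Lemma \ref{supply}(b) and Proposition \ref{sym}, the class $\gamma(\beta)^{26C_0}\gamma(\lambda)^{2c+26C_0}$ vanishes on $Q(\Rr^{2A+2})$. We have $c>A$ by Lemma \ref{margin}, so Lemma \ref{cancel} can be applied $26C_0$ times. As $2A+2-26C_0\geq n+1$, it follows that $\gamma(\lambda)^{2c+26C_0}$ vanishes on $Q(\Rr^{n+1})$.

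Finally, $D(j+4)\geq D(j)+2$ for all $j\geq 0$, because $m+\alpha(m)$ increases by at most $2$ when $m$ increases by $1$. Hence $2c+26C_0\leq D(n+C)$ for a constant $C$.
\end{proof}

\section{Periodicity for the four-group}\label{period}
In this section we prove Proposition \ref{ring}. For a complex representation $U$ of a group, with Euler class $a:S^0\to S^U$, form the equivariant spectrum
$$
\cP=\bigvee_{s\geq 0}S^{sU}.
$$
Let $w:S^U\wedge\cP\to\cP$ be the shift, and let $\cM$ be the cofibre of $aw-2:\cP\to\cP$. The summand $s=0$ gives a map $\Ss\to\cM$.

\begin{prop}\label{torsion}
Let $G=\Zz/2\times\Zz/2$, and let $U$ be the sum of its three non-trivial complex characters. In the $2$-local genuine $G$-equivariant stable homotopy category, the cofibre $\cM/\Ss$ is annihilated by a power of $a$.
\end{prop}

For the group $\Zz/2$ the analogous statement is closely related to Landweber's theorem \cite{landweber} on the degrees of equivariant maps on fixed points. Equivariant periodicity in general is discussed by Behrens and Carlisle \cite{BC}.

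\begin{proof}[Proof of Proposition \ref{ring}]
Form $\cM$ fibrewise over $B\Gamma$, using the bundle $U$ of Section \ref{prelim}. We claim that over $BH$ the cofibre $\cM/\Ss$ is annihilated by some power $a^j$, $j\geq 1$. If $\delta=1$, then $H=G$ and this follows from Proposition \ref{torsion}. If $\delta=0$, take geometric fixed points in that proposition for a subgroup of order $2$. This gives the statement for $\Zz/2$ and its non-trivial character, which we pull back by $\lambda$.

It follows that $a^j:\Ss\to S^{jU}$ extends to a map $\rho_0:\cM\to S^{jU}$ over $BH$. The map $\iota^*\rho_0$ is another extension, and the difference factors through $\cM/\Ss$. So $a^j\rho_0$ is $\iota$-invariant up to homotopy.

Put $R=\tau_{\geq 0}\End(\cM)$ and $C_0=2j$. Let $\rho$ be the composite of $a^j\rho_0$ with the map $R\to\cM$ given by evaluation on $\Ss\to\cM$.

The shift commutes with $aw-2$ up to homotopy, and so extends to a map of cofibre sequences. This gives a class $w$ of degree $-U$ in $\End(\cM)$-cohomology, which lifts to $R$ because $S^U$ is connective. The endomorphism $aw-2$ of $\cM$ has zero composite with both $\cP\to\cM$ and $\cM\to\Sigma\cP$. Hence $(aw-2)^2=0$, and this implies $4=(aw)^2(3-aw)$. Take $W=w^2(3-aw)$.
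\end{proof}

To prove Proposition \ref{torsion} we use a finite $G$-spectrum with good vanishing lines. The construction is J.~H.~Smith's, as in \cite{HS}. Its equivariant use on projective spaces of representations is due to Kuhn and Lloyd \cite{KL}.

Recall that $Q_0$, $Q_1$ and $P^1_2$, of degrees $1$, $3$ and $6$, act as differentials on any module over the Steenrod algebra. We need two cases of the theorem of Anderson and Davis \cite{AD} (see also \cite{MW}), for a finite module $J$.
\par\noindent(V1) If $J$ is acyclic for $Q_0$, then $\Ext^{l,l+i}(J,\Ff_2)=0$ for $i<2l-\text{const}$.
\par\noindent(V2) If $J$ is acyclic for $Q_0$, $Q_1$ and $P^1_2$, then $\Ext^{l,l+i}(J,\Ff_2)=0$ for $i<6l-\text{const}$.

\noindent Cohomology now has coefficients $\Ff_2$, and $\Phi^K$ denotes geometric fixed points.

\begin{lem}\label{F}
There is a finite $2$-local $G$-spectrum $F$ with the following properties.
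\par\noindent{\rm (a)} $H^*(F)$ is acyclic for $Q_0$, $Q_1$ and $P^1_2$.
\par\noindent{\rm (b)} $H^*(\Phi^KF)$ is acyclic for $Q_0$ for each subgroup $K$ of order $2$.
\par\noindent{\rm (c)} The Borel cohomology of $F$ maps onto $H^*(F)$, and the $G/K$-Borel cohomology of $\Phi^KF$ maps onto $H^*(\Phi^KF)$.
\par\noindent{\rm (d)} There is a map $F_0\to F$, where $F_0$ is a finite spectrum with trivial action and non-zero rational homology, whose cofibre lies in the thick subcategory generated by the orbits $G/K_+$ with $K\neq G$.
\end{lem}
\begin{proof}
The hook lengths of the partition $(3,2,1)$ are odd, so its Young symmetrizer gives an idempotent $\mathsf e\in\Zz_{(2)}[\Sigma_6]$. If $J$ is an $\Ff_2$-vector space of dimension at most $2$, then $\mathsf eJ^{\otimes 6}=0$, because of the antisymmetrization over a column of length $3$. If $J$ is a rational vector space of dimension at least $3$, then $\mathsf eJ^{\otimes 6}\neq 0$. A differential on $J$, extended to $J^{\otimes 6}$ as a derivation, has homology $\mathsf eH(J)^{\otimes 6}$ on $\mathsf eJ^{\otimes 6}$.

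Let $Z\cong\Rr P^4$ be the projective space of the sum of the trivial representation $\Rr^2$ and the three non-trivial real characters of $G$. Choose a base point in $P(\Rr^2)$. Put
$$
F_1=\mathsf e\,\Sigma^\infty Z^{\wedge 6},\qquad F_2=\mathsf e\,\Sigma^\infty(\Cc P^4)^{\wedge 6},\qquad F=F_1\wedge F_2,
$$
with trivial action on $F_2$.

The reduced cohomology of $\Rr P^4$ has $Q_0$-homology zero and $Q_1$-homology of dimension $2$. So $H^*(F_1)$ and $H^*(F)$ are acyclic for $Q_0$ and $Q_1$. The coproduct of $P^1_2$ is $P^1_2\otimes 1+Q_1\otimes Q_1+1\otimes P^1_2$. Hence $P^1_2$ acts as a derivation on any tensor product in which one factor is concentrated in even degrees. Its homology on $\tilde H^*(\Cc P^4)$ has dimension $2$. So $H^*(F_2)$ and $H^*(F)$ are acyclic for $P^1_2$. This proves (a).

For $K$ of order $2$ we have $Z^K=\Rr P^2\sqcup\Rr P^1$, whose reduced $Q_0$-homology has dimension $2$. This proves (b). Property (c) holds for projective spaces of representations, and passes to smash products and retracts.

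For (d), take $F_0=\mathsf e\,\Sigma^\infty(Z^G)^{\wedge 6}\wedge F_2$. The space $Z^G$ consists of a circle and three points, so its reduced rational homology in degree $0$ has dimension $3$. That of $\Cc P^4$ is even and has dimension $4$.
\end{proof}

\begin{lem}\label{omega}
For some $j$ there are $G$-maps $\omega_s:S^{sU}\wedge F\to S^{jU}\wedge F$, $s\geq 0$, with $\omega_0=a^j$ and $a\,\omega_{s+1}=2\,\omega_s$.
\end{lem}
\begin{proof}
Let $E$ be the smash product of $F$ with its dual. It inherits properties (a) and (b), by filtering the cohomology of the dual by degree. It also inherits (c), which says that the smash product with $H\Ff_2$ is Borel equivalent to a wedge of suspensions of $H\Ff_2$ with trivial action. Let $E_s$ be the cofibre of $a^s:S^{-sU}\wedge E\to E$, and take $G$-fixed points to obtain a cofibre sequence
$$
Z_s\to Z_0\to Y_s,\qquad Z_s=(S^{-sU}\wedge E)^G,\quad Y_s=(E_s)^G .
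$$
Since $\Phi^GE_s$ is trivial, isotropy separation gives a cofibre sequence
$$
Y'_s\to Y_s\to Y''_s,\qquad Y'_s=(E_s)_{hG},\quad Y''_s=\bigvee_{|K|=2}(\Phi^KE_s)_{h(G/K)} .
$$

By (c), $H^*(E_{hG})$ is free over the polynomial ring $H^*(BG)$, so multiplication by the cohomology Euler class of $sU$ is injective on it. Up to suspension, $H^*(Y'_s)$ is the cokernel, twisted by the Thom class of $-sU$. Filter it by degree in $H^*(BG)$. This is a filtration by submodules over the Steenrod algebra, and its quotients are sums of modules $\Sigma^iH^*(E)$ with $i\geq -6s$. In the same way, as $U^K$ has real dimension $2$, $H^*(Y''_s)$ is filtered by sums of modules $\Sigma^iH^*(\Phi^KE)$ with $i\geq -2s$. By (V2) and (V1) there is a constant $l_0\geq 0$ such that, for all $s$, the Adams $E_2$-terms of $Y'_s$ and $Y''_s$ vanish in stems $\leq 2$ and filtrations $\geq s+l_0$.

Let $I$ be the fibre of $\Ss\to H\Ff_2$, and write $I^l$ for its smash powers. Let $Y$ be $Y'_s$ or $Y''_s$, let $i\leq 1$, and let $l\geq s+l_0$. The vanishing of the $E_2$-term shows that the image of $\pi_i(I^{l+1}\wedge Y)$ in $\pi_i(I^l\wedge Y)$ has infinite Adams filtration. It is therefore zero, since $I^l\wedge Y$ is bounded below and of finite type. Consequently
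\begin{equation}\label{dies}
\pi_i(I^{l+2}\wedge Y_s)\to\pi_i(I^l\wedge Y_s)\quad\text{is zero for $i\leq 1$ and $l\geq s+l_0$.}
\end{equation}

Let $h\in\pi_0(I)$ be the lift of $2$, and regard $h^l$ as an element of $\pi_0(I^l\wedge Z_0)$ by means of the identity map of $F$. Put $l=s+l_0+2$. The class $4h^l$ is the image of $h^{l+2}$, so by \eqref{dies} it lifts to a class $\chi'_s\in\pi_0(I^l\wedge Z_s)$. The image of $a\chi'_{s+1}$ in $\pi_0(I^l\wedge Z_s)$ and the class $2\chi'_s$ both map to $8h^l$. Their difference therefore comes from $\pi_1(I^l\wedge Y_s)$. By \eqref{dies} again, it vanishes in $\pi_0(Z_s)$.

So the images $\chi_s\in\pi_0(Z_s)$ of the $\chi'_s$ are $G$-maps $S^{sU}\wedge F\to F$ with $a\chi_{s+1}=2\chi_s$ and $\chi_0=2^j$, where $j=l_0+4$. Put $\omega_s=2^sa^{j-s}$ for $s\leq j$, and $\omega_s=\chi_{s-j}$ for $s\geq j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torsion}]
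Let $\sigma:\cP\to\cP/\Ss=S^U\wedge\cP$ be the projection. Then $\cM/\Ss$ is the cofibre of $a-2\sigma:\cP\to S^U\wedge\cP$. The iterate $\sigma^s$ vanishes on the summand $S^{iU}$ when $s>i$. So
$$
\Psi=\sum_{s\geq 0}\omega_s\sigma^s:\ \cP\wedge F\to S^{jU}\wedge\cP\wedge F
$$
is defined. By Lemma \ref{omega},
$$
\Psi\,(a-2\sigma)=(a-2\sigma)\,\Psi=a^{j+1}.
$$
Hence $a^{2j+2}$ annihilates $(\cM/\Ss)\wedge F$.

We pass from $F$ to the sphere by a thick subcategory argument, in the manner of \cite{HPS}. The finite $G$-spectra $F'$ such that $(\cM/\Ss)\wedge F'$ is annihilated by some power of $a$ form a thick subcategory. It contains $F$. It contains $G/K_+$ for $K\neq G$, because $U^K\neq 0$ and so $a$ restricts to zero on $K$. By Lemma \ref{F}(d) it contains $F_0$. As $F_0$ has non-zero rational homology, the thick subcategory theorem \cite{HS} shows that it contains $\Ss$.
\end{proof}

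\end{document}
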